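\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title[Volumes of canonical $\bQ$-Fano $3$-folds in characteristic $p$]{The optimal upper bound for anti-canonical volumes of canonical $\bQ$-Fano threefolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field of characteristic $p\geq 5$, every canonical weak $\bQ$-Fano $3$-fold satisfies $(-K_X)^3\leq 72$, with equality exactly when its anti-canonical model is $\bP(1,1,1,3)$ or $\bP(1,1,4,6)$. For $\bQ$-factorial $3$-folds of Picard number $1$, this holds in every characteristic.
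\end{abstract}

\keywords{weak $\bQ$-Fano threefolds, anti-canonical volumes, positive characteristic, foliations}
\subjclass[2020]{14J45, 14J30, 14G17, 14E30}
\maketitle
\tableofcontents

\section{Introduction}
Unless another field is named, varieties are defined over an algebraically closed field $k$ of characteristic $p>0$.

By a {\it canonical weak $\bQ$-Fano $3$-fold} we mean a normal projective $3$-fold $X$ with canonical singularities such that $-K_X$ is nef and big. We drop the word ``weak'' when $-K_X$ is ample. Nothing is assumed about the Cartier index of $K_X$.

How large can the {\it anti-canonical volume} $(-K_X)^3$ be? Over $\mathbb{C}$, the answer was reached in several stages:
\begin{enumerate}
\item $(-K_X)^3\leq 72$ if $-K_X$ is ample and Cartier (Prokhorov \cite{Pro05});
\item $(-K_X)^3\leq 324$ in general (Jiang--Zou \cite[Theorem~1.1]{JZ21});
\item $(-K_X)^3\leq 72$ if $X$ is $\bQ$-factorial with $\rho(X)=1$ (Jiang--Liu--Liu \cite{JLL25});
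\item $(-K_X)^3\leq 72$ in general, with a description of the equality case (Jiang--Zhang--Zou \cite[Theorem~1.1]{JZZ25}).
\end{enumerate}
These proofs depend on vanishing theorems, on Reid's Riemann--Roch formula, and on the classification of terminal singularities and their contractions. Such tools are not available in general in characteristic $p$. For $p>5$, there are boundedness results under additional hypotheses on a boundary \cite{Das18}, on Seshadri constants \cite{Zhu17}, or on the Gorenstein index and other data \cite{Sat24}. Boundedness in sufficiently large characteristic is treated in \cite{Jia26}.

We prove that the optimal complex bound holds as soon as $p\geq 5$.

\begin{thm}\label{mainthm}
Let $X$ be a canonical weak $\bQ$-Fano $3$-fold. If $p\in\{2,3\}$, assume that $X$ is $\bQ$-factorial with $\rho(X)=1$. Then
$$(-K_X)^3\leq 72.$$
Equality holds if and only if the anti-canonical model of $X$ is $\bP(1,1,1,3)$ or $\bP(1,1,4,6)$.
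\end{thm}

A complex canonical weak $\bQ$-Fano $3$-fold has semi-ample $-K_X$, so it can be reduced modulo large primes together with a resolution. Hence Theorem~\ref{mainthm} implies the inequalities (1)--(4), none of which is used in its proof. The hypothesis $p\geq 5$ enters only in the reduction to the $\bQ$-factorial case of Picard number $1$, which needs the full minimal model program. We do not settle the remaining cases in characteristics $2$ and $3$.

Let us outline the argument. Suppose that $(-K_X)^3\geq 72$. Then the tangent sheaf is unstable, and its Harder--Narasimhan filtration gives a foliation. In characteristic $p$ a foliation need not have leaves, so we pass to the purely inseparable quotient and repeat the construction there. The large volume forces the slopes to grow geometrically along the resulting infinite tower, and this makes the tower converge to a fibration. We obtain either a pencil of small degree or a map onto a surface of small degree (Theorem~\ref{thm tower}). No assumption on the singularities is needed for this.

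If $\rho(X)\geq 2$ and no divisor can be contracted, then for a suitable polarization neither map exists (Proposition~\ref{prop reduction}). If $\rho(X)=1$, the second kind of map produces the first (Proposition~\ref{prop surface base}). The general member of the pencil might be non-normal, so we work with the generic member, which is a log del Pezzo surface over an imperfect field. It is not klt, and a sharp estimate for such surfaces (Theorem~\ref{thm surface}) gives the number $72$.

Several ideas come from earlier work. Contracting divisors until only flips remain is taken from \cite{JZZ25}. Unstable tangent sheaves of Fano $3$-folds were exploited in \cite{SB97, JLL25}. Lemma~\ref{lem jets} is a characteristic $p$ version of the jet estimate of Bie and Yu \cite{BY26}, who build on work of Lyu and Zhang. Towers of foliations are studied in \cite{Eke87, Gra25}, and our proof that they are algebraic is modeled on \cite{Bos01, BM16}. The constant $\frac56$ in Theorem~\ref{thm surface} is the counterpart of the threshold $\frac16$ in \cite[Theorem~3.3]{JZ21}. Section rings are used to treat an equality case in a similar way in \cite{BY26}.

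Section~\ref{sec 2} collects the tools. Section~\ref{sec 3} treats non-klt log del Pezzo surfaces, and Section~\ref{sec 4} treats towers of quotients. Theorem~\ref{mainthm} is proved in Section~\ref{sec 5}.

\section{Preliminaries}\label{sec 2}
Our terminology follows \cite{KM, Kol13}. The boundary of a pair is an effective $\bQ$-divisor, whose coefficients may exceed $1$. A $\bQ$-Cartier divisor and its pullback to a higher model are often denoted by the same letter. We write $\Fr$ for the absolute Frobenius morphism.

\subsection{Minimal models and adjunction}
Log resolutions of $3$-folds exist by \cite{CP}. The MMP and dlt modifications for surfaces over any field are available by \cite{Tan18}.

\begin{thm}\label{thm MMP}
Let $(Y,\Delta)$ be a projective $\bQ$-factorial dlt $3$-fold pair and let $Y\to Z$ be a projective contraction.
\begin{enumerate}
\item {\rm (\cite{HX15, Bir16, BW17, HW22a})} If $p\geq 5$, then there is a $(K_Y+\Delta)$-MMP over $Z$ ending with a minimal model or a Mori fiber space. In particular, projective klt $3$-folds have small $\bQ$-factorializations.
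\item {\rm (\cite[Theorem~1.1]{HW22b})} For any $p$, if $Y\to Z$ is birational, $Z$ is $\bQ$-factorial, and $\lfloor\Delta\rfloor$ contains the exceptional locus, then there is a $(K_Y+\Delta)$-MMP over $Z$ ending with a minimal model.
\end{enumerate}
\end{thm}

\begin{lem}[{cf. \cite[Section~3]{JZZ25}}]\label{lem contraction}
Assume that $p\geq 5$. Let $X$ be a $\bQ$-factorial canonical weak $\bQ$-Fano $3$-fold and $X\dashrightarrow X'$ a birational contraction to a $\bQ$-factorial projective $3$-fold. Then
\begin{enumerate}
\item $X'$ is canonical and $\Vol(-K_{X'})\geq (-K_X)^3$;
\item if equality holds and $-K_{X'}$ is ample, then $X'$ is the anti-canonical model of $X$;
\item for every $\bQ$-divisor $D$ on $X'$ there is a terminating $D$-MMP.
\end{enumerate}
\end{lem}
\begin{proof}
On a common resolution, $G=K_X-K_{X'}$ is effective by the negativity lemma. This gives (1). In (2), $G=0$ by \cite[Theorem~A]{FKL16}, which implies that subtracting a non-zero effective divisor from a nef and big divisor lowers the volume.

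A klt pair stays klt after adding a suitable member of an ample $\bQ$-linear system \cite{Tan17}. So there is a klt pair $(X,\Delta)$ with $K_X+\Delta\sim_\bQ 0$. Its transform on $X'$ is klt with big boundary. Hence a small positive multiple of $D$ is $\bQ$-linearly equivalent to $K_{X'}+\Delta'$ for a klt pair $(X',\Delta')$, and Theorem~\ref{thm MMP}(1) applies.
\end{proof}

For the equality case we need a special case of $F$-regular inversion of adjunction.

\begin{thm}[{\cite{Das15}}]\label{thm Das}
Let $D$ be a prime divisor on a normal variety $W$ of any dimension such that $K_W+D$ is $\bQ$-Cartier. If the normalization of $D$ is smooth and the different on it is zero, then $D$ is normal.
\end{thm}

\subsection{Adjoint divisors on smooth surfaces}
\begin{lem}\label{lem ruling}
Let $M$ be a nef $\bQ$-divisor on a smooth projective surface $B$ such that $M^2\geq 9$ and $K_B+M$ is not big. Then either $B$ has a $\bP^1$-fibration whose fiber $\ell$ satisfies $M\cdot \ell\leq 2$, or $M$ is numerically the pullback of $\OO(3)$ by a birational morphism $B\to\bP^2$.
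\end{lem}
\begin{proof}
For $t<1$, the divisor $K_B+tM$ is not pseudo-effective. As $M$ stays nef under pushforward, a $(K_B+tM)$-MMP contracts only $(-1)$-curves. It ends with a ruled surface on which $tM\cdot\ell<2$, or with $\bP^2$, on which the image $M'$ of $M$ has degree less than $3/t$. These numbers have bounded denominators. So for $t$ close to $1$ we get $M\cdot \ell\leq 2$ or $\deg M'\leq 3$. In the second case $9\leq M^2\leq M'^2\leq 9$, so $M$ is the pullback of $M'$.
\end{proof}

\subsection{Degrees and rational maps}
\begin{setting}\label{setting}
Let $X$ be a $\bQ$-factorial normal projective $3$-fold such that $L=-K_X$ is big, and put $V=\Vol(L)$. Fix an ample $\bQ$-divisor $A$ and define
$$\deg D=\frac{A^2\cdot D}{A^2\cdot L}.$$
A {\it quotient} of $X$ of {\it order} $d$ is a finite purely inseparable morphism $X\to X'$ of degree $d$ onto a normal variety. Degrees of divisors and sheaves on $X'$ are computed after pulling back to $X$. The divisor $L$ is the pullback of a $\bQ$-Cartier $\bQ$-divisor $L'$ on $X'$, with $\deg L'=1$ and $\Vol(L')=V/d$.
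\end{setting}

Let $f\colon X\dashrightarrow B$ be a dominant rational map to a smooth projective variety. It is defined in codimension $1$, so divisors on $B$ pull back to $X$. If $B$ is a curve, we call $f$ a {\it pencil}, and its {\it degree} is the degree of the pullback of a point. If $B$ is a surface, we define a class $P_f\in N^1(B)_\bQ$ by
$$P_f\cdot D=\deg f^*D.$$
This class is nef and non-zero.

If $\nu$ is a generically finite morphism of smooth projective surfaces and $P$ is nef, then $\nu^*\nu_*P-P$ is pseudo-effective, so
\begin{equation}\label{eq push}
(\nu_*P)^2\geq P^2.
\end{equation}
Thus replacing $k(B)$ by its algebraic closure in $k(X)$ increases neither $P_f^2$ nor the degree of a pencil.

\subsection{Slopes}
Let $X'$ be a quotient of $X$. Sheaves on $X'$ are torsion-free, and we disregard closed subsets of codimension at least $2$. A sheaf is {\it strongly semistable} if all its Frobenius pullbacks are semistable. Put
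$$\mu^+(\cG)=\sup_e\, p^{-e}\mu_{\max}(\Fr^{e*}\cG).$$
We say that $\cG$ has {\it weights} $w_1,\dots,w_n$ if some $\Fr^{e*}\cG$ has a filtration with strongly semistable factors whose slopes, repeated according to rank, are $p^ew_1,\dots,p^ew_n$. These notions are compatible with purely inseparable pullback. A sheaf of rank $2$ has weights $\mu^+(\cG)\geq-\mu^+(\cG^\vee)$, since it is either strongly semistable or has a Frobenius pullback destabilized by a subsheaf of rank $1$.

Tensor products of strongly semistable sheaves are strongly semistable (\cite{RR84}; apply \cite[Theorem~6.1]{Lan04} on a resolution). The same then holds for symmetric powers, and for the graded pieces of the {\it truncated symmetric algebra}, which is the symmetric algebra modulo $p$-th powers of linear forms. Indeed, these are quotients of tensor powers with the same slope. So all these constructions act on weights as they do on the degrees of a sum of line bundles.

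\begin{lem}\label{lem weights}
Let $\lambda=(\lambda_1,\dots,\lambda_j)$ have positive entries, with product $\Lambda$ and sum $|\lambda|$, and put
$$\phi(r)=\frac{j}{j+1}(j!\,\Lambda r)^{1/j}.$$
Suppose that $\cG$ has weights $w_n\leq m-n\cdot\lambda$, indexed by distinct $n\in\bZ_{\geq0}^j$. Then a subsheaf of $\cG$ of rank $r$ has degree at most $r(m+|\lambda|-\phi(r))$.
\end{lem}
\begin{proof}
The degree is at most the sum of the $r$ largest weights. The corresponding cubes $n+[0,1]^j$ fill a subset of the positive orthant of volume $r$. The mean of $x\cdot \lambda$ on this subset is at least its mean on the simplex $\{x\cdot\lambda\leq \text{const}\}$ of volume $r$, which is $\phi(r)$.
\end{proof}

\begin{lem}[{cf. \cite{MR83}}]\label{lem Cartier}
Put $c=\mu_{\min}(T_{X'})$ and let $\cG$ be semistable of rank at most $3$. If $c\geq 0$, then $\cG$ is strongly semistable. If $c<0$ and $\cG$ has rank $2$, then $\mu^+(\cG)\leq\mu(\cG)+\frac{|c|}{2p}$.
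\end{lem}
\begin{proof}
Suppose that $e\geq1$ is minimal such that $\Fr^{e*}\cG$ is unstable. Let $\mathcal A$ be the maximal destabilizing subsheaf and $\mathcal B$ the quotient. By Cartier descent, the canonical connection does not preserve $\mathcal A$, so it gives a non-zero map $T_{X'}\to\mathcal A^\vee\otimes\mathcal B$. One of $\mathcal A,\mathcal B$ has rank $1$, hence $c\leq \mu_{\max}(\mathcal B)-\mu(\mathcal A)<0$. Both assertions follow.
\end{proof}

\subsection{Foliations}
Let $\cF$ be a term of rank $j\in\{1,2\}$ in the Harder--Narasimhan filtration of $T_{X'}$, and put $\cQ=T_{X'}/\cF$. Suppose that
\begin{equation}\label{eq closed}
\deg\cF>\mu_{\max}(\cQ)\quad\text{and}\quad \mu_{\min}(\Fr^*\cF)>\mu_{\max}(\cQ).
\end{equation}
Then the maps $\wedge^2\cF\to\cQ$ and $\Fr^*\cF\to\cQ$ induced by the bracket and the $p$-th power vanish, so $\cF$ is a $p$-closed foliation. By \cite{Eke87}, the functions killed by $\cF$ define a purely inseparable morphism $\pi\colon X'\to X''=X'/\cF$ of degree $p^j$, with an exact sequence
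\begin{equation}\label{eq Ekedahl}
0\to\cQ\to\pi^*T_{X''}\to\Fr^*\cF\to0.
\end{equation}
The last map is dual to $\Fr^*(dy)\mapsto d(y^p)$ for $y\in k(X')$. It follows that
\begin{equation}\label{eq step}
\begin{gathered}
\deg T_{X''}=\deg T_{X'}+(p-1)\deg\cF,\qquad \mu_{\min}(T_{X''})\geq\mu_{\min}(T_{X'}),\\
\mu^+(T_{X''})\leq\max\{\mu^+(\cQ),\,p\mu^+(\cF)\}.
\end{gathered}
\end{equation}

\section{Non-klt log del Pezzo surfaces over imperfect fields}\label{sec 3}
In this section $\bK$ is any infinite field. We fix a projective surface pair $(S,\Delta)$ with $H^0(\OO_S)=\bK$, a resolution $\tilde S\to S$, and a rational number $\frac23\leq t<1$ such that
\begin{enumerate}
\item[(S1)] $\lfloor\Delta\rfloor\neq0$ and $N=-(K_S+\Delta)$ is ample;
\item[(S2)] $K_{\tilde S}+\frac1tN$ is pseudo-effective;
\item[(S3)] if $t=\frac23$, then $N-4M$ is pseudo-effective for some nef Cartier divisor $M\not\equiv 0$ on $\tilde S$.
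\end{enumerate}
We begin by passing to a simpler model.

\begin{lem}\label{lem plt}
There is a projective plt pair $(Y,E)$, with $Y$ birational to $S$, $\rho(Y)=1$ and $E$ prime, such that $N_Y=-(K_Y+E)$ is ample and $N_Y-N$ is pseudo-effective on a common resolution. In particular $N_Y^2\geq N^2$. If equality holds, then $(Y,E)\simeq(S,\Delta)$.
\end{lem}
\begin{proof}
Call a $\bQ$-factorial pair $(Y,B)$ on a model of $S$ {\it admissible} if the part $G$ of $B$ with coefficients $\geq1$ is non-zero, $(Y,B-G)$ is klt, $-(K_Y+B)$ is nef, and $-(K_Y+B)-N$ is pseudo-effective on a common resolution. A dlt modification of $(S,\Delta)$, with the crepant boundary, is admissible.

Given an admissible pair, every $G$-positive extremal ray is $(K_Y+B-G)$-negative, so we can run a $(-G)$-MMP. It never contracts all of $G$, and it is $(K_Y+B)$-non-positive. Hence it preserves admissibility, and also the property of being plt. It ends with a Mori fiber space on which $G$ is relatively ample. If the base were a curve, then $-(K_Y+B)$ would have degree at most $1$ on the generic fiber, and (S2) would give $t\leq\frac12$. So we reach a klt surface $Y$ with $\rho(Y)=1$. Let $E$ be a component of $G$ on it. If $(Y,E)$ is plt, we stop.

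Otherwise let $s\leq1$ be the log canonical threshold of $E$. Take a dlt modification of $(Y,sE)$, which is not an isomorphism, and run the MMP over $Y$ whose boundary is the reduced exceptional divisor. It contracts every exceptional curve, as $Y$ is klt. Before the last step we have a plt pair $(Y',E')$, where $E'$ is the only exceptional curve and is an lc place of $(Y,sE)$. Let $\tilde E$ be the strict transform of $E$. For $s'<s$ close to $s$, the pair $(Y',E'+s'\tilde E)$ is plt, and
$$-(K_{Y'}+E'+s'\tilde E)=-(K_Y+sE)+(s-s')\tilde E$$
is nef. So this pair is admissible, and the previous paragraph applied to it gives the required plt pair.

Finally, $N_Y^2\geq N_Y\cdot N\geq N^2$. If equality holds, then $N_Y\equiv N$ by the Hodge index theorem, and $Y\simeq S$ by ampleness. The second construction was then not used, because it strictly enlarges the divisor. So $E$ is a non-klt place of $(S,\Delta)$, that is, $\Delta\geq E$. As $\Delta\equiv E$, we get $\Delta=E$.
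\end{proof}

\begin{thm}\label{thm surface}
Under {\rm(S1)--(S3)}, we have
$$t\leq\frac56\quad\text{and}\quad \Big(\frac1tN\Big)^2\leq\frac{4}{2t-1}.$$
If the second inequality is an equality, then $S\simeq\bP_\bK(1,r_1,r_2)$, where $r_1,r_2$ are coprime with $r_2/r_1=2t-1$, and $\Delta$ is the zero divisor of the first coordinate.
\end{thm}
\begin{proof}
Take $(Y,E)$ from Lemma~\ref{lem plt}. The curve $E$ is regular. Put $\bK'=H^0(\OO_E)$ and $n=[\bK':\bK]$. In this proof, intersection numbers on $Y$ and its resolutions are divided by $n$.

By \cite[3.35]{Kol13}, the minimal resolution of a singular point $x_i\in E$ of $Y$ is a chain of projective lines over the residue field $\bK(x_i)$, meeting at rational points, with $E$ attached at one end. If $r_i$ is its determinant, then $r_iD$ is Cartier at $x_i$ for every Weil divisor $D$, and
\begin{equation}\label{eq diff}
0<N_Y\cdot E=2-\sum_i[\bK(x_i):\bK']\Big(1-\frac1{r_i}\Big).
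\end{equation}

\medskip
{\bf Step 1}: There are at most two points $x_i$, and they are $\bK'$-rational.
\medskip

Otherwise, by \eqref{eq diff}, the list in which $r_i$ is repeated $[\bK(x_i):\bK']$ times is $(s,s)$, $(2,2,s)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. Let $r$ be the least common multiple of the list. In each case $N_Y\cdot E\leq\frac2r$, and every Weil divisor meets $E$ in $\frac1r\bZ$. By (S2), $(K_Y+\frac1tN_Y)\cdot E\geq0$, so
$$\frac1r\leq E^2\leq\Big(\frac1t-1\Big)\frac2r.$$
Thus $t=\frac23$. But then (S3) gives $N_Y\cdot E\geq\frac4r$, a contradiction.

\medskip
{\bf Step 2}: Comparison with a toric surface.
\medskip

On the minimal resolution, the preimage of $E$ is now a chain $D_1,\dots,D_l$ of projective lines over $\bK'$. Start with a basis $v_0,v_1$ of $\bZ^2$ and put $v_{i+1}=-(D_i^2)v_i-v_{i-1}$. Let $v$ be the vector attached to $E$, and let $\{e_1,e_2\}=\{v_0,v_{l+1}\}$. Since $E^2>0$, the vectors $e_1,v,e_2$ define a complete toric surface, in which the curve attached to $v$ gives a chain with the same intersection matrix. Allowing $r_i=1$, and numbering so that $r_1\geq r_2$, we have
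$$mv+r_1e_1+r_2e_2=0,\qquad E^2=\frac{m}{r_1r_2},\qquad N_Y\equiv\frac{r_1+r_2}{m}E,$$
where $m=|\det(e_1,e_2)|$.

Make toric blow-ups until the rays through $-e_1$, $-e_2$ and $-e_1-e_2$ appear in the chain. Make the corresponding blow-ups over $Y$, at nodes of the chain or at general $\bK'$-points of its end components, and call the result $\tilde Y$. Divisors supported on the chain have the same intersection numbers on the two surfaces, both with each other and with the canonical class.

Let $(x_1,x_2)$ be $(1,0)$, $(0,1)$ or $(1,1)$, and put $w=-x_1e_1-x_2e_2$. The convex function
$$y_1e_1+y_2e_2\longmapsto m\max\{0,-x_2y_1,-x_1y_2\}$$
defines an effective nef integral toric divisor supported on the chain. Its intersection numbers with the toric boundary curves are the coefficients of the relation $x_1e_1+x_2e_2+w=0$, written in primitive vectors. Let $C_w$ be the divisor with the same coefficients on $\tilde Y$. It is effective and non-negative on its components, hence nef. The toric computation gives
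$$-K_{\tilde Y}\cdot C_w\geq x_1+x_2+1,\qquad \frac1tN_Y\cdot C_w=\max_i\frac{x_i}{\beta_i},\qquad\text{where }\beta_i=\frac{tr_i}{r_1+r_2}.$$
Now (S2), applied with $(1,0)$ and $(1,1)$, gives $\beta_1\leq\frac12$ and $\beta_2\leq\frac13$. Therefore $t=\beta_1+\beta_2\leq\frac56$ and
\begin{equation}\label{eq vol Y}
\Big(\frac1tN_Y\Big)^2=\frac{1}{m\beta_1\beta_2}\leq\frac{1}{\frac12(t-\frac12)}=\frac4{2t-1}.
\end{equation}

\medskip
{\bf Step 3}: The constant field and the equality case.
\medskip

The nef divisor $C=C_{-e_i}$ satisfies $C^2=0$ and $K_{\tilde Y}\cdot C=-2$. By Riemann--Roch, a multiple of $C$ defines a fibration $\tilde Y\to\Lambda$ whose generic fiber has genus $0$. The component $D$ of the chain attached to $-e_i$ satisfies $D\cdot C=1=-\frac12K_{\tilde Y}\cdot C$, so $D\to \Lambda$ has degree $1$. Hence $\bK'=H^0(\OO_\Lambda)=\bK$. Thus $n=1$, and \eqref{eq vol Y} is the required inequality.

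If equality holds, then $(S,\Delta)=(Y,E)$, $m=1$ and $\beta_1=\frac12$. So $r_2/r_1=2t-1$, and $r_1,r_2$ are coprime because $v$ is primitive. The divisors $C_{-e_2}$ and $C_{-e_1}$ are fibers of two morphisms to $\bP^1_\bK$, and they contain $E$ with coefficients $r_1$ and $r_2$. General fibers of these morphisms meet the chain on opposite sides of $E$. So their images $G_1\sim r_1E$ and $G_2\sim r_2E$ satisfy $E\cap G_1\cap G_2=\emptyset$. The three divisors define a finite morphism $Y\to\bP_\bK(1,r_1,r_2)$ of degree $r_1r_2E^2=1$, which is an isomorphism.
\end{proof}

\section{Towers of purely inseparable quotients}\label{sec 4}
In this section we work in Setting~\ref{setting} and assume that $V\geq72$. For a quotient $X'$ of order $d$, we write $a\geq b\geq c$ for the Harder--Narasimhan slopes of $T_{X'}$, repeated according to rank, and put $u=a+b+c=\deg T_{X'}$. For $X'=X$ we have $u=d=1$.

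\begin{lem}[{cf. \cite{BY26}}]\label{lem jets}
If $c>0$, then $abc\leq\frac{64d}{27V}<\frac{d}{30}$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem Cartier}, $T_{X'}$ has weights $a,b,c$. Let $m$ be sufficiently divisible. The trivial sheaf of rank $r=h^0(mL')$ embeds in the sheaf of principal parts of $\OO(mL')$ of high order. The latter is filtered by the sheaves $\operatorname{Sym}^i\Omega_{X'}\otimes\OO(mL')$. So Lemma~\ref{lem weights} gives $\frac34(6abc\,r)^{1/3}\leq m+u$. Let $m\to\infty$, and note that $6r/m^3\to V/d$.
\end{proof}

The next result turns a tower with growing slopes into a fibration.

\begin{prop}\label{prop algebraic}
Let $X_0$ be a quotient of order $d$ and let $j\in\{1,2\}$. For $i\geq0$, let $X_{i+1}=X_i/\cF_i$, where $\cF_i$ is a $p$-closed foliation of rank $j$. Suppose that there are $\lambda_1,\dots,\lambda_j>0$, with product $\Lambda$, such that $\cF_i$ has weights $\lambda_{i,l}\geq p^i\lambda_l$ for $1\leq l\leq j$.

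Then $\bigcap_i k(X_i)$ is the function field of a smooth projective variety $B$ of dimension $3-j$. For a suitable choice of $B$, the induced map $f\colon X\dashrightarrow B$ satisfies the following:
\begin{enumerate}
\item if $j=2$, then $f$ is a pencil of degree at most $\frac{d}{V\Lambda}$;
\item if $j=1$, then $P_f^2\leq\frac{d}{V\Lambda}$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\bK_e=k(X_e)$ and $\bK_\infty=\bigcap_e\bK_e$. We first note that
\begin{equation}\label{eq indep}
\parbox{0.8\textwidth}{finitely many elements of $\bK_0$ which are linearly independent over $\bK_\infty$ are linearly independent over $\bK_e$ for $e\gg0$.}
\end{equation}
Indeed, one subset is maximal independent over $\bK_e$ for all large $e$. The coefficients expressing the other elements in terms of it are unique, so they lie in $\bK_\infty$.

Let $L'$ be the divisor on $X_0$ which pulls back to $L$, and let $\pi_e\colon X_0\to X_e$ be the natural morphism. For sufficiently divisible $m$, put $\cG_e=\pi_e^*\pi_{e*}\OO(mL')$. For the quotient $\pi$ by one foliation $\cF$, the powers of the ideal of the diagonal filter $\pi^*\pi_*\cG$, and the graded sheaf is $\cG$ tensored with the truncated symmetric algebra of $\cF^\vee$. By induction, $\cG_e$ has weights
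$$m-\sum_{i<e}\sum_l n_{i,l}\lambda_{i,l}\leq m-\sum_l\Big(\sum_{i<e}n_{i,l}p^i\Big)\lambda_l,\qquad 0\leq n_{i,l}<p.$$
So Lemma~\ref{lem weights} applies to $\cG_e$, with a bound independent of $e$.

Let $r_m$ be the dimension of the $\bK_\infty$-span of $H^0(mL')$. By \eqref{eq indep}, $\OO^{\oplus r_m}$ embeds in $\cG_e$ for $e\gg0$. Thus $r_m=O(m^j)$. As $L'$ is big, $\bK_0/\bK_\infty$ has transcendence degree $j'\leq j$. On the other hand,
$$p^{je}=[\bK_0:\bK_e]\leq[\bK_0:\bK_0^{p^e}\bK_\infty]=O(p^{j'e}).$$
Hence $j'=j$.

Choose a smooth projective model $B$ of $\bK_\infty$. After blowing up $B$, we may assume that $f\colon X_0\dashrightarrow B$ maps no divisor into a subset of codimension $2$. Let $\cE$ be the direct image on $B$ of $\OO(mL')$, pulled back to the normalized graph of $f$. Then $h^0(\cE)=h^0(mL')$. For a subsheaf $\cE'\subset\cE$ of rank $r$, the natural map $f^*\cE'\to\cG_e$ is injective for $e\gg 0$ by \eqref{eq indep}. So
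\begin{equation}\label{eq slope}
\deg f^*c_1(\cE')\leq r\big(m+|\lambda|-\phi(r)\big).
\end{equation}
For $x\geq0$, the maximum of $r(x-\phi(r))$ over $r\geq0$ is $\frac{x^{j+1}}{(j+1)!\,\Lambda}$.

Suppose that $j=2$, and let $\beta$ be the degree of the pencil. Take $\cE'$ to be the subsheaf generated by global sections. On a curve, a globally generated bundle has $h^0$ at most its degree plus its rank. So \eqref{eq slope} gives $h^0(mL')\leq\frac{m^3}{6\Lambda\beta}+O(m^2)$, which proves (1).

Suppose that $j=1$. We may assume that $P=P_f$ is big. Choose a very ample divisor $H$ and an integer $n$ such that $nP-H$ is pseudo-effective and $H/n$ is close to $P$. For $i\geq 0$, let $\cE_i\subset\cE(-iH)$ be the subsheaf generated by global sections, and put $x_i=m+|\lambda|-iH\cdot P$. The class $c_1(\cE_i)$ is nef. By \eqref{eq slope} for $\cE_i(iH)$, we have $\cE_i=0$ if $x_i<0$, and otherwise
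$$H\cdot c_1(\cE_i)\leq nP\cdot c_1(\cE_i)\leq\frac{nx_i^2}{2\Lambda}.$$
Restricting $\cE_i$ to a general member of $|H|$ gives
$$h^0(\cE(-iH))-h^0(\cE(-(i+1)H))\leq H\cdot c_1(\cE_i)+r_m.$$
Summing over $i$, we get $h^0(mL')\leq\frac{nm^3}{6\Lambda\, H\cdot P}+O(m^2)$. Letting $H/n$ tend to $P$ proves (2).
\end{proof}

\begin{lem}\label{lem rank two}
Suppose that a quotient $X'$ and a number $\alpha$ satisfy
\begin{equation}\label{eq alpha}
\mu^+(T_{X'})\leq\alpha,\qquad u-\alpha>\frac12,\qquad \alpha\Big(u-\alpha-\frac14\Big)\geq\frac{2d}{15}.
\end{equation}
Then $X$ has a pencil of degree at most $\frac5{48}$.
\end{lem}
\begin{proof}
If $c\geq\frac14$, then the positive vector $(\alpha,u-\alpha-\frac14,\frac14)$ majorizes $(a,b,c)$. Its product is therefore at most $abc$, which contradicts Lemma~\ref{lem jets}. Hence $c<\frac14$, and $b\geq u-\alpha-c>\frac14$.

So the Harder--Narasimhan filtration has a term $\cF$ of rank $2$. Its two weights are at most $\alpha$ and have sum $u-c>u-\frac14$. In particular both exceed $\frac14$, and \eqref{eq closed} holds. By \eqref{eq step}, the invariants of $X'/\cF$ satisfy
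$$d'=p^2d,\qquad u'-\tfrac14\geq p\big(u-\tfrac14\big),\qquad\mu^+(T_{X'/\cF})\leq p\alpha.$$
Thus \eqref{eq alpha} holds for $X'/\cF$ and $p\alpha$. Repeating, we get an infinite tower with foliations $\cF_i$ of rank $2$. Their weights $\lambda_{i,1}\geq\lambda_{i,2}>\frac14$ are at most $p^i\alpha$ and have sum at least $p^i(u-\frac14)$. The quotient sheaves $\cQ_i$ have degree less than $\frac14$.

There is no non-zero map from $\Fr^*\cF_i$ to the pullback of $\cQ_{i+1}$. So in \eqref{eq Ekedahl}, the pullback of $\cF_{i+1}$ does not contain $\cQ_i$, and hence embeds in $\Fr^*\cF_i$. Therefore $p^{-i}\lambda_{i,l}$ is non-increasing in $i$. The limits satisfy $\lambda_1,\lambda_2\leq\alpha$ and $\lambda_1+\lambda_2\geq u-\frac14$. So they are positive, and
$$\lambda_1\lambda_2\geq\alpha(\lambda_1+\lambda_2-\alpha)\geq\frac{2d}{15}.$$
Proposition~\ref{prop algebraic} gives a pencil of degree at most $\frac{15}{2V}\leq\frac5{48}$.
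\end{proof}

We come to the main result of this section.

\begin{thm}\label{thm tower}
In Setting~\ref{setting}, suppose that $V\geq72$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $X$ has a pencil of degree less than $\frac2{17}$;
\item[(b)] there is a dominant rational map $f$ from $X$ to a smooth projective surface with $P_f^2<\frac1{36}$;
\item[(c)] $V=72$, and there is a dominant rational map $X\dashrightarrow\bP^2$ such that the pullback of a line has degree $\frac16$.
\end{enumerate}
\end{thm}
\begin{proof}
Assume that (a) fails. By Lemma~\ref{lem rank two}, no quotient satisfies \eqref{eq alpha}.

\medskip
{\bf Step 1}: Construction of the tower.
\medskip

We construct quotients $X=X_0\to X_1\to\cdots$ such that
$$w_i:=\frac{u_i-\frac35}{d_i}\geq\frac25.$$
This holds for $i=0$. Suppose that $X_i$ is given, and drop the index $i$. Note that $u\geq1$ and $u^2\geq\frac{24}{25}d$. The number $\alpha=u-\frac35$ satisfies the last two conditions in \eqref{eq alpha}, since $\frac25\cdot\frac7{20}>\frac2{15}$. Therefore
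\begin{equation}\label{eq large}
\mu^+(T_{X_i})>u-\tfrac35.
\end{equation}
By Lemma~\ref{lem Cartier}, $T_{X_i}$ is then unstable. Let $\cF_i$ be its maximal destabilizing subsheaf. It has slope $a>0$ and satisfies \eqref{eq closed}. This is clear in rank $1$, and follows from Lemma~\ref{lem Cartier} in rank $2$. Put $X_{i+1}=X_i/\cF_i$.

\medskip
{\bf Case 1}: $\cF_i$ has rank $1$. Lemma~\ref{lem Cartier} shows that $\mu^+(T_{X_i})=a$. So $q_i:=u-a<\frac35$ by \eqref{eq large}. Since
\begin{equation}\label{eq rec}
u_{i+1}=pu_i-(p-1)q_i,\qquad d_{i+1}=pd_i,
\end{equation}
we get $w_{i+1}\geq w_i$.

\medskip
{\bf Case 2}: $\cF_i$ has rank $2$. We claim that $p=2$ and $c\leq-u$. If not, we show that $X_{i+1}$ satisfies \eqref{eq alpha}. Here $u=2a+c$, $u_{i+1}=2pa+c$ and $d_{i+1}=p^2d$.

If $c\geq0$, then $u-\frac35<a\leq\frac u2$. This forces $u<\frac65$, so $u=d=1$ and $a>\frac25$. Take $\alpha=pa$. Then $u_{i+1}-\alpha=1+(p-2)a$, and
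$$\alpha\big(u_{i+1}-\alpha-\tfrac14\big)\geq\tfrac{2p}5\cdot\tfrac{3p}8>\tfrac2{15}p^2.$$

If $c<0$, take $\alpha=pa+\frac{|c|}2$. It bounds $\mu^+(T_{X_{i+1}})$ by Lemma~\ref{lem Cartier} and \eqref{eq step}, and
$$\alpha=\tfrac p2u+\tfrac{p+1}2|c|,\qquad u_{i+1}-\alpha=\tfrac p2u+\tfrac{p-3}2|c|.$$
For $p\geq3$, we have $u_{i+1}-\alpha>\frac12$, and the product in \eqref{eq alpha} is at least $\frac5{24}p^2u^2\geq\frac15d_{i+1}$. For $p=2$ and $|c|<u$, we again have $u_{i+1}-\alpha>\frac12$, and the product is at least
$$\big(u+\tfrac32|c|\big)\big(\tfrac34u-\tfrac12|c|\big)\geq\tfrac58u^2\geq\tfrac3{20}d_{i+1}.$$
This proves the claim.

Let $i$ be the first index for which Case 2 occurs. Then $u_{i+1}=2u_i-c_i\geq3u_i$ and $d_{i+1}=4d_i$. If $i=0$, then $w_1\geq\frac35$. If $i>0$, then by \eqref{eq step},
$$2a_0-1\geq-c_0\geq-c_i\geq u_i\geq u_1=1+a_0.$$
So $u_1\geq3$ and $w_i\geq w_1\geq\frac65$, which gives $w_{i+1}\geq\frac34w_i\geq\frac35$. For $l>i$ we have $-c_l\leq-c_i<u_l$, so Case 2 does not occur again.

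Thus the tower is infinite. Case 2 occurs at most once, and after it $w_l\geq\frac35$.

\medskip
{\bf Step 2}: The limit fibration.
\medskip

Let $i_0$ be the least index from which only Case 1 occurs. For $i\geq i_0$,
$$a_{i+1}>u_{i+1}-\tfrac35=u_i+(p-1)a_i-\tfrac35>a_i>b_i.$$
So in \eqref{eq Ekedahl}, the pullback of $\cF_{i+1}$ is not contained in $\cQ_i$, and it embeds in $\Fr^*\cF_i$. Hence $a_i/d_i$ is non-increasing. As $a_i/d_i>w_i$, its limit $\mu$ is at least $w_{i_0}$. Proposition~\ref{prop algebraic}, applied to $X_{i_0}$ with $\lambda_1=\mu d_{i_0}$, gives a map $f\colon X\dashrightarrow B$ to a surface such that $P=P_f$ satisfies
\begin{equation}\label{eq P}
P^2\leq\frac1{V\mu}.
\end{equation}
Assume that (b) fails too. Then $P^2\geq\frac1{36}$, so $\frac25\leq\mu\leq\frac12$ and $i_0=0$.

\medskip
{\bf Step 3}: The map $f$ is separable.
\medskip

Use the notation $\bK_e$, $\bK_\infty$ from Proposition~\ref{prop algebraic}, and take $y\in\bK_0\setminus\bK_1$. Since $\cF_{i+1}$ maps non-trivially to $\Fr^*\cF_i$, induction gives $y^{p^i}\in\bK_i\setminus\bK_{i+1}$ for all $i$. Hence $\bK_0^p\bK_{e+1}=\bK_1$. This field has degree $p^e=[\bK_0^p:\bK_e^p]$ over $\bK_{e+1}$, so $\bK_0^p$ and $\bK_{e+1}$ are linearly disjoint over $\bK_e^p$.

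By \eqref{eq indep}, it follows that $p$-th powers of $\bK_\infty$-independent elements of $\bK_0$ are again $\bK_\infty$-independent. This is MacLane's criterion for the separability of $\bK_0/\bK_\infty$.

\medskip
{\bf Step 4}: The geometry of $B$.
\medskip

Put $\kappa=-K_B\cdot P$. By Step 3, the differential embeds $\cQ_i$ in the pullback of $T_B$, so $q_i\leq\kappa$. Then \eqref{eq rec} gives $a_i\geq u_i-\kappa\geq p^i(1-\kappa)$. Therefore $\kappa\geq1-\mu$.

Put $M=\frac{1-\mu}{P^2}P$. Then $(K_B+M)\cdot P\leq0$, so $K_B+M$ is not big. By \eqref{eq P},
$$M^2\geq V\mu(1-\mu)^2\geq9,$$
and $M^2=9$ forces $V=72$, $\mu=\frac12$ and $P^2=\frac1{36}$. Apply Lemma~\ref{lem ruling}. A fibration with $M\cdot\ell\leq2$ would give a pencil of degree
$$P\cdot\ell\leq\frac{2P^2}{1-\mu}\leq\frac1{36\mu(1-\mu)}\leq\frac{25}{216}<\frac2{17}.$$
So $M=18P$ is the pullback of $\OO_{\bP^2}(3)$, and (c) holds.
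\end{proof}

\section{Proof of the main theorem}\label{sec 5}

\subsection{Reduction to Picard number one}
\begin{prop}\label{prop reduction}
Assume that $p\geq5$. A $\bQ$-factorial canonical weak $\bQ$-Fano $3$-fold of volume at least $72$ has a birational contraction to a $\bQ$-factorial canonical $\bQ$-Fano $3$-fold of Picard number $1$.
\end{prop}
\begin{proof}
Among the $\bQ$-factorial projective targets of birational contractions, let $X$ have the least Picard number. By Lemma~\ref{lem contraction}, $X$ is canonical and $L=-K_X$ has volume at least $72$. Every birational step of an MMP on $X$ is small. Assume that $\rho(X)\geq2$. We shall find a polarization which contradicts Theorem~\ref{thm tower}.

\medskip
{\bf Step 1}: Linear forms attached to Mori fiber spaces.
\medskip

Let $Y\to Z$ be a Mori fiber space reached from $X$ by an MMP, with general fiber $G$. Then $\dim Z\geq1$. As $Y$ is canonical and $p\geq5$, $G$ is a smooth conic or a del Pezzo surface with Du Val singularities \cite[Theorems~3.3 and~3.7]{BT22}. Define a linear form on $N^1(X)=N^1(Y)$ by
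$$\gamma_G(D)=\begin{cases}D\cdot G&\text{if }\dim G=1,\\ 4(-K_G\cdot D|_G)/K_G^2&\text{if }\dim G=2.\end{cases}$$
It is non-negative on effective divisors, and $\gamma_G(L)=2\dim G$.

If $\dim G=2$, then every nef integral divisor $M\not\equiv0$ on a resolution of $G$ satisfies $-K_G\cdot M\geq K_G^2/4$. To see this, push $M$ to the minimal resolution. The claim is clear if $K_G^2\leq4$ or $G=\bP^2$. If $5\leq K_G^2\leq8$ and $-K_G\cdot M=1$, then $M^2$ is odd, which contradicts the Hodge index theorem.

Let $f\colon X\dashrightarrow B$ be a dominant map to a smooth projective curve or surface. Its indeterminacy locus on $Y$ meets $G$ in codimension at least $2$. Hence
\begin{equation}\label{eq gap}
\gamma_G(f^*N)\in\{0\}\cup[1,\infty)\quad\text{for every nef integral divisor }N\text{ on }B.
\end{equation}
When $B$ is a surface, define a nef class $P_G$ by $P_G\cdot D=\gamma_G(f^*D)$. There are three possibilities:
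\begin{enumerate}
\item[(i)] $f(G)$ is a point, and $P_G=0$;
\item[(ii)] $f(G)$ is a curve $\Gamma$, and $P_G=s\Gamma$ with $s\geq1$;
\item[(iii)] $G$ dominates $B$, and $P_G^2\geq16/K_G^2\geq\frac{16}9$ by \eqref{eq push}.
\end{enumerate}

\medskip
{\bf Step 2}: A form for which all fibrations are large.
\medskip

Choose $Y_1\to Z_1$ with $\dim Z_1$ minimal. If $k(Z_1)\cap\dots\cap k(Z_i)$ contains a non-constant function, let $F$ be its polar divisor on $X$, and let $Y_{i+1}\to Z_{i+1}$ be the output of a $(-F)$-MMP. Then $F$ is relatively ample, so this function is not in $k(Z_{i+1})$. All these fields are algebraically closed in $k(X)$, so the transcendence degree of the intersection drops. We stop with $\bigcap_{i=1}^nk(Z_i)=k$, where $2\leq n\leq1+\dim Z_1$.

Put $\gamma=\sum_i\gamma_{G_i}$. Either $n=2$, or $n=3$ and all $G_i$ are curves. So $\gamma(L)\leq8$. A pencil is non-constant on some $G_i$, so by \eqref{eq gap} its fiber $F$ satisfies
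\begin{equation}\label{eq pencil large}
\gamma(F)\geq1\geq\tfrac18\gamma(L).
\end{equation}
For a map to a surface $B$, write $P_i=P_{G_i}$ and $P_\gamma=\sum_i P_i$. We claim that
\begin{equation}\label{eq surface large}
P_\gamma^2\geq\tfrac1{32}\gamma(L)^2.
\end{equation}

First, $P_\gamma^2>0$. Otherwise every non-zero $P_i$ is of type (ii), and the curves $\Gamma$ are numerically proportional, have square $0$, and move in families covering $B$. They are then contracted by a fibration of $B$ over a curve, contrary to \eqref{eq pencil large}.

Next, if $P_i\cdot P_j>0$, then $P_i\cdot P_j\geq1$. This follows from \eqref{eq gap} if one of them is of type (ii), and from the Hodge index theorem otherwise. Suppose that at least two of the $P_i$ are non-zero. Since $P_\gamma^2>0$, the Hodge index theorem shows that they are not pairwise orthogonal. So $P_\gamma^2\geq2$, and \eqref{eq surface large} holds.

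Finally, $P_j=0$ means that $k(Z_j)$ is the algebraic closure of $k(B)$ in $k(X)$, which happens for at most one $j$. It remains to consider $n=2$, with $P_j=0$ and $P_i^2>0$. If $G_i$ is a curve, then $P_i^2\geq1$ and $\gamma(L)=4$. If $G_i$ is a surface, then it dominates $B$, since $k(Z_i)\not\subset k(Z_j)$. In that case $P_i^2\geq\frac{16}9$ and $\gamma(L)=6$. This proves \eqref{eq surface large}.

\medskip
{\bf Step 3}: Approximation by a polarization.
\medskip

Take an ample divisor $H$ and a small $\delta>0$, and put $\gamma'=\gamma+\delta H^2$. The set of pseudo-effective classes with $\gamma'=1$ is compact. Let $D$ maximize the volume on it. The volume is continuously differentiable on the big cone \cite{Cut15}, so its differential at $D$ is a positive multiple of $\gamma'$.

A rational class near $D$ becomes nef after an MMP, which is small. So $D$ is a limit of rational classes $A$, each ample on some small $\bQ$-factorial modification of $X$. The differential of the volume at $A$ is $3A^2$. Thus we can choose $A$ such that a positive multiple of $A^2$ is as close to $\gamma'$ as we like.

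Given $\epsilon>0$, we therefore obtain a model and a polarization for which $\deg\geq(1-\epsilon)\gamma/\gamma(L)$ on effective divisors. By \eqref{eq pencil large} and \eqref{eq surface large}, every pencil has degree at least $\frac{1-\epsilon}8$, and every map $f$ to a surface has $P_f^2\geq\frac{(1-\epsilon)^2}{32}$. For small $\epsilon$, this excludes all three cases of Theorem~\ref{thm tower}, a contradiction.
\end{proof}

In the next two subsections, $p$ is arbitrary and $X$ is a $\bQ$-factorial canonical $\bQ$-Fano $3$-fold with $\rho(X)=1$. We use Setting~\ref{setting} with $A=L$, so that $D\equiv(\deg D)L$ for every divisor $D$.

\subsection{The case of a map to a surface}
\begin{prop}\label{prop surface base}
If $f\colon X\dashrightarrow B$ is a dominant map to a smooth projective surface with $P_f^2<\frac1{36}$, then $X$ has a pencil of degree less than $\frac19$.
\end{prop}
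\begin{proof}
We may assume that $k(B)$ is algebraically closed in $k(X)$. Add a small ample $\bQ$-divisor to $P=P_f$ to get $P'$ with $\eta:=P\cdot P'<\frac1{36}$. Put $H=P'/\eta$, and choose a rational number $0<s<\frac12$ with $s^2>9\eta$. Then $P\cdot H=1$ and $(sH)^2\geq s^2/\eta>9$.

Take a log resolution $Y\to X$, with exceptional divisors $E_i$, on which $f$ becomes a morphism $g$. Since $f^*H\equiv L$, we can write
$$L\equiv g^*H+\sum m_iE_i,\qquad K_Y+L=\sum(\alpha_i-1)E_i,$$
where $m_i\geq0$, and $\alpha_i\geq1$ as $X$ is canonical. Let $e>0$ and $n_i$ be the degrees of $L$ and $E_i$ on the generic fiber of $g$. This fiber is a regular curve whose canonical class has degree at least $-2$. So $\sum m_in_i=e$ and $\sum(\alpha_i-1)n_i\geq e-2$. In particular some $n_i$ is positive, and
$$\sum\alpha_in_i\geq\max\{1,e-1\}\geq\frac e2=\frac12\sum m_in_i.$$
Hence some $E=E_i$ dominates $B$ and satisfies $\alpha_i>sm_i$.

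Let $\Theta$ be a general effective $\bQ$-divisor in the class of $sg^*H$ plus a small ample class. Then $(Y,\sum E_i+\Theta)$ is dlt. Over $X$, its log canonical divisor is numerically equivalent to an exceptional divisor with positive coefficient along $E$. By the negativity lemma, the MMP of Theorem~\ref{thm MMP}(2) contracts $E$.

Let $E'$ be the normalization of the transform of $E$ just before it is contracted, and let $\Theta'$ be the transform of $\Theta$ at that stage. The different is effective, so $K_{E'}+\Theta'|_{E'}$ is negative on a nef curve class on $E'$. Let $\tilde E$ be a common resolution of $E$ and $E'$. As $\Theta$ is nef, the negativity lemma shows that the pullback of $\Theta'$ to $\tilde E$ is at least that of $\Theta$. Consequently $K_{\tilde E}+sg^*H$ is not pseudo-effective.

By Lemma~\ref{lem ruling}, $\tilde E$ has a $\bP^1$-fibration with $sg^*H\cdot\ell\leq2$. The divisors $g_*\ell$ on $B$ satisfy
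$$P\cdot g_*\ell\leq\eta H\cdot g_*\ell\leq\frac{2\eta}s<\frac19.$$
If the Albanese variety of $B$ is trivial, then these divisors are linearly equivalent, and two of them span the required pencil. Otherwise they are contracted by the Albanese map, and its Stein factorization is the required pencil.
\end{proof}

\subsection{The case of a pencil}
\begin{prop}\label{prop pencil}
Suppose that $X$ has a pencil of degree less than $\frac16$, or a dominant map to $\bP^2$ such that the pullback of a line has degree $\frac16$. Then $V\leq72$. If $V=72$, then $X$ is isomorphic to $\bP(1,1,1,3)$ or $\bP(1,1,4,6)$.
\end{prop}
\begin{proof}
Take a pencil $X\dashrightarrow C$ of degree $\beta<\frac16$ if there is one. Otherwise take the pencil given by the lines through a point of $\bP^2$, so that $\beta=\frac16$. We may assume that $\bK=k(C)$ is algebraically closed in $k(X)$.

\medskip
{\bf Step 1}: The inequality.
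\medskip

Let $\sigma\colon\Gamma\to X$ be the normalized graph, $\tilde F$ a general fiber of $\Gamma\to C$, and $F=\sigma_*\tilde F\equiv\beta L$. Write
$$K_\Gamma+2\tilde F+\Delta=\sigma^*(K_X+2F).$$
The pencil is not a morphism and $X$ is $\bQ$-factorial, so the reduced exceptional divisor $E$ of $\sigma$ is non-zero. The fibers of $\sigma$ are finite over $C$. Hence each component of $E$ dominates $C$ and lies over a curve of $X$.

Localize at the generic point of such a curve, and use intersection theory on normal surfaces. Let $E_i$ be an exceptional curve, with normalization $E_i^\nu$, and put $h=h^0(\OO_{E_i^\nu})$. Then $(K_\Gamma+E)\cdot E_i\geq-2h$ by adjunction, and $\tilde F\cdot E_i\geq h$ because $\tilde F$ is Cartier and $\sigma$-ample. So $E-\Delta$ is relatively nef there, and the negativity lemma gives $\Delta\geq E$. Note also that $C\simeq\bP^1$, because exceptional curves over a canonical surface germ have rational geometric components.

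Let $S$ be the generic fiber of $\Gamma\to C$, and put $t=1-2\beta$. Then $L|_S$ is ample, and
$$-(K_S+\Delta|_S)\equiv tL|_S,\qquad(L|_S)^2=\beta V.$$
So (S1) holds. Condition (S2) holds because $K_W+L$ is effective on any resolution $W$ of $\Gamma$. If $\beta=\frac16$, then (S3) holds with $M$ the pullback of a line. Theorem~\ref{thm surface} now gives $\beta\geq\frac1{12}$ and
$$V\leq\frac4{\beta(1-4\beta)}\leq72.$$

\medskip
{\bf Step 2}: The equality case.
\medskip

Suppose that $V=72$. Then $\beta=\frac1{12}$ or $\frac16$, and by Theorem~\ref{thm surface}, $S$ is $\bP_\bK(1,2,3)$ or $\bP_\bK(1,1,3)$ respectively. Spreading out, $\tilde F$ is the same weighted projective plane over $k$, and $E$ cuts out on it the zero divisor $D$ of a coordinate of weight $1$.

Let $F'\sim F$ be another member of the pencil. The divisor $D'=\sigma^*F'|_{\tilde F}$ is supported on $D$ and has class $\beta L|_{\tilde F}\equiv6\beta D$. So $D'=\frac12D$ or $D$. In both cases
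$$R'=\bigoplus_{i\geq0}H^0(\tilde F,\lfloor iD'\rfloor)$$
is a polynomial ring, with weights $(1,4,6)$ or $(1,1,3)$. The sum of these weights is $\frac1\beta-1$.

Consider the normal graded ring $R=\bigoplus_{i\geq0}H^0(X,iF')$, and let $x\in R_1$ define $F$. Restriction embeds $R/(x)$ in $R'$. As $\tilde F\to F$ is finite and birational, and both rings are non-zero in degree $1$, the ring $R'$ is the normalization of $R/(x)$.

The Albanese morphism of $X$ is constant, since $\rho(X)=1$ and $X$ contains a rational curve. Hence $K_X\sim_\bQ-\frac1\beta F$. So $\omega_R^{[l]}\simeq R(-l/\beta)$ for sufficiently divisible $l$, and $\operatorname{Spec}R$ is $\bQ$-Gorenstein. By adjunction, the different on $\operatorname{Spec}R'$ is an effective homogeneous $\bQ$-divisor whose degree is the sum of the weights minus $\frac1\beta-1$. Therefore it is zero.

By Theorem~\ref{thm Das}, $R/(x)=R'$. Thus the $4$-dimensional ring $R$ is generated by $4$ elements, of degrees $(1,1,4,6)$ or $(1,1,1,3)$. It is a polynomial ring, and $X=\operatorname{Proj}R$ is as claimed.
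\end{proof}

\subsection{Proof of Theorem~\ref{mainthm}}
\begin{proof}[Proof of Theorem~\ref{mainthm}]
Suppose that $(-K_X)^3\geq72$.

Assume first that $X$ is $\bQ$-factorial with $\rho(X)=1$. By Theorem~\ref{thm tower} and Proposition~\ref{prop surface base}, the hypothesis of Proposition~\ref{prop pencil} is satisfied. So $(-K_X)^3=72$, and $X$ is $\bP(1,1,1,3)$ or $\bP(1,1,4,6)$.

Now let $p\geq5$ and let $X$ be arbitrary. Replace $X$ by a small $\bQ$-factorialization, and take the birational contraction $X\dashrightarrow X'$ given by Proposition~\ref{prop reduction}. By Lemma~\ref{lem contraction} and the first case,
$$72\leq(-K_X)^3\leq(-K_{X'})^3\leq72.$$
Hence $X'$ is one of the two weighted projective spaces, and it is the anti-canonical model of $X$.

Conversely, both spaces are Gorenstein toric, hence canonical in every characteristic, and their volumes are $6^3/3=12^3/24=72$.
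\end{proof}

\end{document}
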